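\documentclass{article}
\title{Congruence Subgroups and Hopf Algebras\\ in Arbitrary Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\usepackage{amsmath,amssymb,amsthm,endnotes}

\makeatletter
\renewcommand{\subsection}{\@startsection{subsection}{2}{0em}%
{\baselineskip}{-0em}{\bfseries\normalsize}}
\makeatother

\theoremstyle{definition}
\newtheorem*{thm}{Theorem}
\newtheorem*{prop}{Proposition}
\newtheorem*{lemma}{Lemma}
\newtheorem*{cor}{Corollary}
\newtheorem*{defn}{Definition}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\FPdim}{FPdim}
\DeclareMathOperator{\diag}{diag}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\coev}{\mathrm{coev}}
\newcommand{\ot}{\otimes}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cC}{\mathcal{C}}
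\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Fp}{\overline{\mathbb{F}}_p}
\newcommand{\gs}{\mathfrak{s}}
\newcommand{\gt}{\mathfrak{t}}
\newcommand{\gr}{\mathfrak{r}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fT}{\mathfrak{T}}
\newcommand{\fR}{\mathfrak{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[1]{\par\smallskip\noindent(#1)\ }

\begin{document}
\maketitle

\begin{abstract}
\noindent
The congruence subgroup theorem of Sommerh\"auser and Zhu is extended to
nonsemisimple Hopf algebras and tensor categories in positive
characteristic, and from the center to the entire Hochschild cohomology. It
holds with its original level for the Drinfel'd double of every
finite-dimensional involutory Hopf algebra, and for a subgroup of index
three it holds for the double of every finite-dimensional Hopf algebra in
positive characteristic. The proof lets the absolute Galois group of the
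rationals act on braids instead of on scalars.
\end{abstract}

\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

Rational conformal field theories, modular categories, and factorizable
ribbon Hopf algebras all give rise to projective representations of the
modular group. In conformal field theory, P.~Bantay showed, after partial
results of A.~Coste and T.~Gannon, that the kernel of this representation is
a congruence subgroup.\endnote{\cite{Ban}; \cite{CG}.} Y.~Sommerh\"auser and
Y.~Zhu then obtained the corresponding theorem for Hopf algebras: If $H$ is
semisimple over an algebraically closed field of characteristic zero, the
modular group acts on the center of the Drinfel'd double $D(H)$ with a
congruence kernel, whose level is the exponent
of~$H$.\endnote{\cite{SZ}, Thm.~9.3. All references to this work follow the
numbering of the preprint of October 2007.} S.-H.~Ng and P.~Schauenburg
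extended this to semisimple modular categories in characteristic zero, and
C.~Dong, X.~Lin, and S.-H.~Ng extended it to all linear lifts of their
projective representations.\endnote{\cite{NS}, Thm.~6.8; \cite{DLN},
Thm.~II.}

The representation itself requires neither semisimplicity nor characteristic
zero. It was constructed without these assumptions by V.~Lyubashenko and
S.~Majid, and it was extended from the center to the Hochschild cohomology
by S.~Lentner, S.~N.~Mierach, C.~Schweigert, and
Y.~Sommerh\"auser.\endnote{\cite{LM}; \cite{Ly1}; \cite{LMSS1};
\cite{LMSS2}.} For small quantum groups over the complex numbers, the twist
has infinite order, so that the kernel has infinite index. In this
situation, the congruence property has been studied on a subspace of the
center, the Higman ideal.\endnote{\cite{CKWZ}.} In positive characteristic,
this obstruction is absent, because P.~Etingof and S.~Gelaki have shown that
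there every finite-dimensional Hopf algebra has finite
exponent.\endnote{\cite{EG}, Sec.~4.} The congruence subgroup theorem
therefore makes sense as it stands. Its known proofs, however, do not carry
over. They use that the center is determined by characters, and they apply
arbitrary automorphisms of cyclotomic fields to the values of these
characters. We know of no earlier result in positive characteristic beyond
the semisimple cases that lift to characteristic zero and the cases, like
doubles of finite groups, in which the action can be written down
directly.\endnote{\cite{ENO}, Sec.~9; \cite{LMSS3}.}

Our aim is to show that the theorem is nonetheless true. The Drinfel'd
element of $D(H)$, which is used to define the action, is central precisely
when $H$ is involutory, i.e., when $S^2=\id$. In characteristic zero, this
condition is equivalent to semisimplicity. In positive characteristic, it
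also admits, for example, all finite group schemes and their bismash
products. We prove in Theorem~\ref{Double} that, for every
finite-dimensional involutory Hopf algebra over any field, the modular group
acts on the center of $D(H)$, and on its whole Hochschild cohomology, with a
congruence kernel whose level is the exponent of~$H$.

This is deduced from Theorem~\ref{Main}, which treats an arbitrary
factorizable finite tensor category. If the category is pivotal and its
twist has finite order~$N$, the kernel of the projective action of the
modular group on its Hochschild cohomology is a congruence subgroup of
level~$N$. Every linear lift has a congruence kernel, too. The finiteness of
$N$ is necessary, and it is automatic in positive characteristic, so that
all modular categories in positive characteristic are covered. Without a
pivotal structure, only the square of the twist is available, and the group
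that acts is the theta group, which has index three. We prove the congruence
property also for this action, and therefore for the double of every
finite-dimensional Hopf algebra in positive characteristic. In this last
case, we determine the level only up to a factor of two.

From Sommerh\"auser and Zhu we take the strategy of combining an
equivariance theorem with an orbit theorem. In place of their indicators,
which can be interpreted as curves on a torus,\endnote{\cite{SZ},
Sec.~8; \cite{FS}.} we use invariants of torus knots whose colors are
cohomology classes. The essential change is in the orbit theorem, which we
derive from a statement about braids: Over the algebraic closure of a finite
field, the braid that rotates $m$ strands around a central one acts like a
conjugate of its $q$-th power, provided that $q$ is prime to~$m$ and
congruent to~$1$ modulo a number that does not depend on~$m$. The reason is
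the action of the absolute Galois group of~$\Q$ on the profinite braid
groups. That this action is related to braided categories is an idea of
V.~G.~Drinfel'd, and the way in which we extract a conjugacy from it is a
form of the branch cycle argument of M.~Fried.\endnote{\cite{Dr}, \S~4;
\cite{IM}; \cite{Fr}. A Galois action on knots is studied in~\cite{Fu}.}

Section~\ref{SecMod} contains two lemmas on congruence subgroups, and
Section~\ref{SecFact} collects what we need about factorizable categories.
The link invariants are set up in Section~\ref{SecLink}. We prove the
equivariance theorem in Section~\ref{SecAct} and the orbit theorem in
Section~\ref{SecGal}. They are combined in Section~\ref{SecCong}, and
Section~\ref{SecDouble} returns to the Drinfel'd double.

The base field $K$ is algebraically closed, of arbitrary characteristic. For
finite tensor categories, we follow the terminology of~\cite{EGNO}. We
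suppress associativity constraints and identify $(X\ot Y)^*$ with
$Y^*\ot X^*$. A statement is cited by the number of the paragraph that
contains it.

\section{The modular group}\label{SecMod}

\subsection{}\label{Gen}
In the modular group $\Gamma:=\SL(2,\Z)$, we consider the matrices
\[
\gs:=\begin{pmatrix}0&-1\\1&0\end{pmatrix}\qquad
\gt:=\begin{pmatrix}1&1\\0&1\end{pmatrix}\qquad
\gr:=(\gt\gs\gt)^{-1}=\gs\gt\gs^{-1}=\begin{pmatrix}1&0\\-1&1\end{pmatrix}
\]
The group $\Gamma$ is generated by $\gt$ and $\gr$, with the defining
relations $\gt\gr\gt=\gr\gt\gr$ and $(\gt\gr\gt)^4=1$. It acts on columns,
which we write as pairs, so that
\[
\gs(l,m)=(-m,l)\qquad \gt(l,m)=(l+m,m)\qquad \gr(l,m)=(l,m-l)
\]
We write $\Gamma(n)$ for the kernel of the reduction modulo~$n$. A
congruence subgroup is one that contains some $\Gamma(n)$, and its level is
the least possible~$n$. The theta group $\Theta$ is the subgroup generated
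by $\gs$ and~$\gt^2$. It has index three and contains~$\Gamma(2)$.

\subsection{}\label{Level}
The level can be read off from the powers of~$\gt$. For $k=1$, the following
lemma is due to K.~Wohlfahrt.\endnote{\cite{Wo}.}

\begin{lemma}
If a congruence subgroup contains $\gt^n$ and is normalized by $\gs$
and~$\gr^k$, then it contains $\Gamma(kn)$.
\end{lemma}

\begin{proof}
The subgroup contains $\gr^n$, and it contains $\Gamma(n')$ for some
multiple $n'$ of~$kn$. The group $\SL(2,\Z/n')$ is a direct product of
groups $\SL(2,\Z/p^e)$, and the image of $\Gamma(kn)$ is the product of its
projections. Suitable powers of $\gt^n$ and $\gr^n$ agree with $\gt^n$ and
$\gr^n$ in one factor and are trivial in the others. We can therefore work
in a single factor.

If $p\nmid n$, this factor is generated by $\gt^n$ and~$\gr^n$. If
$p\mid n$, a matrix that is congruent to the unit matrix modulo~$n$ has the
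form $\gr^{ni}\diag(d,d^{-1})\gt^{nj}$, where $d$ is its upper left entry.
For $x\in n\Z$, the upper left entry of $\gr^k\gt^x\gr^{-k}$ is $1+kx$. Our
subgroup therefore contains $\diag(d,d^{-1})$ whenever
$d\equiv1\pmod{kn}$, and the assertion follows.
\end{proof}

\subsection{}\label{Lift}
Suppose that a finite-dimensional complex projective representation
of~$\Gamma$ has a congruence kernel of level~$n$. Dong, Lin, and Ng have
deduced from the work of F.~R.~Beyl that each of its linear lifts is then
trivial on $\Gamma(12n)$.\endnote{\cite{DLN}, Sec.~2, lifting theorem and
its proof; \cite{Be}, Thm.~3.9 and Cor.~3.10.} This can be transferred to
any field:

\begin{lemma}
Suppose that $\Gamma(N)$ acts by scalars in a linear representation $\rho$
of~$\Gamma$ over~$K$. Then the kernel of $\rho$ is a congruence subgroup.
Its level is the order of $\rho(\gt)$ and divides~$12N$.
\end{lemma}

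\begin{proof}
The representation factors over $G:=\Gamma/[\Gamma,\Gamma(N)]$. The center
of $G$ has finite index, so that its commutator subgroup is finite by
Schur's theorem. As the abelianization of $\Gamma$ is finite, $G$ is finite.
In every irreducible complex representation of~$G$, the group $\Gamma(N)$
acts by scalars, so that $\Gamma(12N)$ acts trivially by the result just
quoted. Hence $\Gamma(12N)$ has trivial image in~$G$. The statement about
the level now follows from Lemma~\ref{Level}.
\end{proof}

\section{Factorizable categories}\label{SecFact}

\subsection{}\label{Twist}
Let $\cC$ be a finite tensor category over~$K$ with a braiding~$c$. We write
$c^2_{X,Y}:=c_{Y,X}c_{X,Y}$, and we denote the duality morphisms by
$\ev_X:X^*\ot X\to\one$ and $\coev_X:\one\to X\ot X^*$. The equation
\[
c^2_{X,X^*}(\vartheta_X\ot\id)\,\coev_X=\coev_X
\]
defines a natural automorphism $\vartheta$ of the identity functor, which we
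call the double twist. It satisfies
$\vartheta_{X\ot Y}=(c^2_{X,Y})^2(\vartheta_X\ot\vartheta_Y)$.

If $\cC$ is pivotal, we can also form the right partial trace $\theta_X$ and
the left partial trace $\theta'_X$ of $c_{X,X}$. We call $\theta$ the twist.
It satisfies $\theta_{X\ot Y}=c^2_{X,Y}(\theta_X\ot\theta_Y)$, and
conversely every natural automorphism with this property comes from a
pivotal structure. Moreover, $\theta'_X$ is the transpose of $\theta_{X^*}$,
and $\vartheta=\theta\theta'$. In particular, $\theta^N=\id$ implies
$\vartheta^N=\id$. The category is a ribbon category if
$\theta=\theta'$.\endnote{\cite{EGNO}, Sec.~8.9 and~8.10; \cite{Se}, Sec.~4.}

The next lemma is a form of Vafa's theorem. We repeat the argument of
Etingof to make clear that it does not depend on the
characteristic.\endnote{\cite{Et}.}

\begin{lemma}
If $K$ has positive characteristic, then $\vartheta$ has finite order, and
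so does $\theta$ if $\cC$ is pivotal.
\end{lemma}

\begin{proof}
Let $z$ be $\theta$ or~$\vartheta$, so that
$z_{X\ot Y}=(c^2_{X,Y})^j(z_X\ot z_Y)$ with $j=1$ or $j=2$. Unipotent
elements of the finite-dimensional algebra $\End(\id_\cC)$ have finite
order. It therefore suffices to show that $z$ acts by roots of unity on the
simple objects~$V_i$.

Let $P_i$ be the projective cover of~$V_i$, and fix a homomorphism
$v:K^\times\to\mathbb{R}$. For an automorphism $f$ of an object $X\neq0$, we
set
\[
\bar v(f):=\frac1{\FPdim(X)}\sum_i\FPdim(V_i)\;
v\bigl(\det\Hom(P_i,f)\bigr)
\]
This is additive under composition. It is also the average of $v$ over the
eigenvalues of~$f$, weighted with the Frobenius-Perron dimensions of the
generalized eigenobjects. Hence it does not change if $f$ is tensored with
an identity, and $h(X):=\bar v(z_X)$ is bounded. By the hexagon axiom,
$b(X,Y):=\bar v(c^2_{X,Y})$ satisfies $b(X,Y^{\ot n})=n\,b(X,Y)$. But
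$j\,b(X,Y)=h(X\ot Y)-h(X)-h(Y)$ is bounded, so $b=0$. Then
$h(X^{\ot n})=n\,h(X)$, so $h=0$. Thus the scalar $z_{V_i}$ is annihilated
by every~$v$, and is therefore a root of unity.
\end{proof}

\subsection{}\label{Coend}
Let $L:=\int^XX^*\ot X$ be the coend, with its dinatural transformation
$i_X:X^*\ot X\to L$. It coacts on every object by
$\delta_X:=(\id\ot i_X)(\coev_X\ot\id)$. It is a Hopf algebra in~$\cC$, with
unit $1:=i_\one$, a coproduct~$\Delta$, a counit $\eps$ given by
$\eps\,i_X=\ev_X$, and a product $\mu$ determined by
\[
\delta_{X\ot Y}=(\id\ot\id\ot\mu)(\id\ot c_{L,Y}\ot\id)(\delta_X\ot\delta_Y)
\]
It also carries the pairing $\omega:L\ot L\to\one$ defined by
\[
\omega(i_X\ot i_Y)=(\ev_X\ot\ev_Y)(\id\ot c^2_{X,Y^*}\ot\id)
\]
From now on, we assume that $\cC$ is factorizable, i.e., that $\omega$ is
nondegenerate. A modular category is a factorizable ribbon category; it need
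not be semisimple.

A factorizable category is unimodular. This implies that there is a nonzero
integral $\Lambda:\one\to L$, which satisfies
$\mu(\Lambda\ot\id)=\mu(\id\ot\Lambda)=\Lambda\eps$, and that the copairing
$\Delta\Lambda$ is nondegenerate.\endnote{\cite{EGNO}, Sec.~8.10;
\cite{Sh1}, Sec.~6; \cite{Sh2}; \cite{KL}, Sec.~4.2 and~5.2.} Consequently,
\[
\fS:=(\omega\ot\id)(\id\ot\Delta\Lambda)
\]
is an automorphism of~$L$. An element $z\in\End(\id_\cC)$ determines an
endomorphism $\hat z$ of~$L$ by $\hat z\,i_X=i_X(\id\ot z_X)$. These are
exactly the endomorphisms $(f\ot\id)\Delta$ for $f\in\Hom(L,\one)$, so that
$z\mapsto\hat z\Lambda$ is a bijection from $\End(\id_\cC)$ to
$\Hom(\one,L)$.

\subsection{}\label{Hoch}
Endomorphisms of $L$ act on the graded vector space
\[
Z:=\bigoplus_{n\ge0}Z^n\qquad\text{where}\qquad Z^n:=\Ext^n_\cC(\one,L)
\]
and we denote the resulting operators by the same symbols. We have just
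identified $Z^0$ with $\End(\id_\cC)$. If $\cC$ is the category of
finite-dimensional modules over a factorizable Hopf algebra~$A$, then $Z^0$
is the center of~$A$, and more generally $Z^n$ is isomorphic to the
Hochschild cohomology group $HH^n(A,A)$.\endnote{\cite{LMSS1}, Sec.~2
and~4; \cite{LMSS2}, Par.~3.4.}

\section{Links in the solid torus}\label{SecLink}

\subsection{}\label{Diagr}
We use the link invariants of Lyubashenko,\endnote{\cite{Ly2}; \cite{Vi},
Sec.~2.} with two modifications: The category need not be a ribbon category,
and a color may have positive degree. For this reason, we include the
proofs.

Tangles are oriented and framed, and their diagrams carry the blackboard
framing. The rotation number of a closed plane curve is the number of turns
of its tangent. We fix its sign by requiring that a circle whose upper half
is the cap $\ev_X$ has rotation number~$-1$. The curls that represent
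$\theta$ and $\theta'$ raise the framing by~$1$ and change the rotation
number by $+1$ and~$-1$, respectively. The double twist raises the framing
by~$2$ and preserves the rotation number.

In a pivotal category, every diagram whose components are labeled by objects
can be evaluated. Without a pivotal structure, the label of a strand passes
to its left or right dual at each half turn. An arc with adjacent lower ends
$X^*$ and $X$ can then still be evaluated if its closure by a plain cup has
rotation number~$-1$. In both cases, the value is invariant under regular
isotopy.\endnote{\cite{FY}; \cite{Se}, Sec.~4.} Moreover, two diagrams of
the same framed tangle are regularly isotopic if their components have the
same rotation numbers: The curls that a first Reidemeister move would create
or remove can be carried along and cancelled at the end by the Whitney
trick.\endnote{\cite{Tr}.}

By a link, we therefore mean an oriented framed link in the standard solid
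torus together with a rotation number for each component, which is to be
realized by a diagram in a plane annulus. Such a diagram exists if, for each
component, the sum of framing and rotation number is odd. If $\cC$ is not
assumed to be pivotal, all rotation numbers are required to be~$-1$. The
core is the central circle of the annulus, with framing~$0$ and rotation
number~$-1$.

\subsection{}\label{Inv}
Consider a link with $s$ components, colored by elements $x_1,\dots,x_s$
of~$Z$. We always assume that all colors except at most one lie in~$Z^0$.
Open each component at a point, and lead its two ends along a band to the
bottom of the diagram. Then cut the annulus along a ray that goes upward
from the hole. If the components are labeled by objects $X_1,\dots,X_s$, the
resulting tangle defines a morphism
\[
X_1^*\ot X_1\ot\dots\ot X_s^*\ot X_s\to Y^*\ot Y
\]
where $Y$ is the tensor product of the labels along the cut. Its composition
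with $i_Y$ is dinatural in every~$X_j$, and so induces a morphism
$F:L^{\ot s}\to L$.

\begin{defn}
The value of the colored link is $F\circ(x_1\ot\dots\ot x_s)\in Z$.
\end{defn}

For example, the core with the color $x$ has the value~$x$.

\begin{prop}
The value depends only on the isotopy class of the colored link.
\end{prop}

\begin{proof}
(1) The morphism $\omega(F\ot\id):L^{\ot(s+1)}\to\one$ belongs in the same
way to a tangle in a ball, in which an additional arc passes through the
hole. Because $\omega$ induces an isomorphism from $\Ext^n(\one,L)$ to
$\Ext^n(L,\one)$, we can work with this tangle. By Paragraph~\ref{Diagr}, an
isotopy of the link together with its bands has no effect. A renumbering of
the components can be achieved by composing $F$ with braidings $c_{L,L}$,
which only permute the colors. It remains to compare different systems of
bands.

\step2 As the ball is simply connected, two such systems differ by
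isotopies, by changes of crossings between a band and a strand, and by full
twists of bands. Here the strand may be the additional arc or an edge of a
band. Full twists can be obtained from the other moves: If the foot of a
band is rotated once around its component, the band is wrapped once around
that component, and a crossing change turns this wrapping into a full twist.

\step3 Now consider a crossing change between the $j$-th band and a strand.
Pull a finger of this strand along the band to the bottom. If
$V:=X_j^*\ot X_j$, the two tangles then differ only at the bottom, where one
of them has $\id_V\ot\coev_U$ and the other one has
$(c^2_{V,U}\ot\id)(\id_V\ot\coev_U)$. Here $U$ is the label of the finger.

Let $E:=\int_UU\ot U^*$ be the end, with its projections~$\pi_U$. There is a
natural transformation $\eta_V:V\to V\ot E$ such that
\[
(\id\ot\pi_U)\eta_V=(c^2_{V,U}\ot\id)(\id\ot\coev_U)
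\]
and in particular $\pi_U\eta_\one=\coev_U$. Replace the tip of the finger
by~$\pi_U$. Morphisms can be moved through $\pi_U$ just as through a cup, so
the resulting family is still dinatural in all labels. It therefore induces
a morphism
\[
G:L^{\ot j}\ot E\ot L^{\ot(s+1-j)}\to\one
\]
The morphisms of our two tangles arise from $G$ by inserting
$\id_L\ot\eta_\one$ and~$\eta_L$, respectively, in the $j$-th place. As
$\eta$ is a natural transformation between exact functors, it is also
natural with respect to morphisms in the derived category. Hence
$\eta_L\circ x_j=x_j\ot\eta_\one$, whatever the degree of~$x_j$ is, and the
two values agree.
\end{proof}

\subsection{}\label{Moves}
We will compute with these values by means of two rules.

\begin{lemma}\leavevmode
\begin{enumerate}
\item If the color of a component is the value of a second colored link,
then this component can be replaced by the satellite formed with the second
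link.
\item If a component has rotation number $-1$ and color~$\Lambda$, then any
other component can be slid over it, all rotation numbers being kept.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The morphism of the second link is induced by a tangle followed by
some~$i_Y$. Inserting $i_Y$ into an argument of $F$ means labeling the
corresponding arc by~$Y$, i.e., replacing it by parallel strands. Together,
we obtain a diagram of the satellite with a system of bands.

\step2 A family $\alpha_X:X\ot Y\to X\ot Y'$ that is natural in~$X$
determines, by closing the strand~$X$ on the left, a morphism
$\check\alpha:L\ot Y\to Y'$, and we have
$\alpha_X=(\id\ot\check\alpha)(\delta_X\ot\id)$. For a fixed object~$U$, we
can apply this also to the family $\alpha'_X:=\alpha_{X\ot U}$. The formula
for $\delta_{X\ot U}$ and the equation $\mu(\Lambda\ot\id)=\Lambda\eps$ give
\[
\check\alpha'(\Lambda\ot\id_U\ot\id_Y)
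=\id_U\ot\bigl(\check\alpha(\Lambda\ot\id_Y)\bigr)
\]
In the ball considered in the preceding proof, move the place where the
slide occurs to the far left, and open the component colored by $\Lambda$
there. Let $U$ be the label of the strand to be slid, and let $\alpha$ be
the remaining tangle. Then the right-hand side describes the link before the
slide, and the left-hand side describes it afterwards. The tangent of the
strand $X$ in $\alpha$ has total rotation zero, because its closure has
rotation number~$-1$. Following this strand therefore does not change the
rotation number of the other component.
\end{proof}

\section{The action of the modular group}\label{SecAct}

\subsection{}\label{Pair}
For a pair $a=(l,m)$ of relatively prime integers, let $C_a$ be the simple
closed curve on a torus around the core that winds $m$ times along the core
and has linking number $l$ with it. We give it the framing induced by this
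torus, which is~$lm$.

\begin{defn}
For $x,y\in Z$, at least one of which lies in~$Z^0$, we denote by
$W_{a,r}(x,y)$ the value of the link that consists of the curve $C_a$, with
rotation number~$r$ and color~$x$, and of the core, with color~$y$.
\end{defn}

Here $r$ is subject to the restrictions of Paragraph~\ref{Diagr}. From the
definitions of $\mu$ and~$\omega$, we see that $W_{(0,1),-1}(x,y)$ is the
product of $x$ and~$y$, and that
\[
W_{(-1,0),-1}(x,y)=(\omega\ot\id)(x\ot\Delta y)
\]
These two pairings suffice to recognize scalars:

\begin{lemma}
Suppose that $A$ is a degree-preserving endomorphism of $Z$ that satisfies
$A\,W_{a,-1}(x,y)=W_{a,-1}(x,Ay)$ for $a=(0,1)$ and for $a=(-1,0)$. Then $A$
is a scalar multiple of the identity.
\end{lemma}

\begin{proof}
The first condition, with $y=1$, shows that $Ax$ is the product of $x$
and~$A1$ for all $x\in Z$. In particular, $A\Lambda=\lambda\Lambda$, where
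$\lambda:=\eps(A1)$. As $\omega$ is nondegenerate, the second condition
shows that $A$ commutes with all the operators~$\hat z$. Every element of
$Z^0$ has the form $\hat z\Lambda$, so $A1=\lambda1$. Therefore
$Ax=\lambda x$ for all $x\in Z$.
\end{proof}

\subsection{}\label{Equi}
The pairings satisfy the following equivariance theorem:

\begin{thm}
For $a=(l,m)$, we have
\[
\fS\,W_{a,r}(x,y)=W_{\gs a,r}(x,\fS y)\qquad
\hat\vartheta\,W_{a,r}(x,y)=W_{\gt^2a,r}(x,\hat\vartheta y)
\]
If $\cC$ is pivotal, we have in addition
\[
\hat\theta\,W_{a,r}(x,y)=W_{\gt a,r+m}(x,\hat\theta y)\qquad
\hat\theta'\,W_{a,r}(x,y)=W_{\gt a,r-m}(x,\hat\theta'y)
\]
\end{thm}

\begin{proof}
(1) The element $\hat\theta y$ is the value of the core with a
curl~$\theta$. By the first part of Lemma~\ref{Moves}, applying $\hat\theta$
to the value of a link amounts to leading all its strands through such a
curl. This gives the solid torus a positive full twist, which carries
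$C_{(l,m)}$ to $C_{(l+m,m)}$, and it raises the rotation number of each
component by its winding number. The formula for $\hat\theta$ follows. The
argument for $\hat\theta'$ and $\hat\vartheta$ is the same.

\step2 We have $\fS y=W_{(-1,0),-1}(y,\Lambda)$. This is the value of the
link that consists of the core~$O$, colored by~$\Lambda$, and a
meridian~$O'$, colored by~$y$, whose linking number with $O$ is~$-1$. To
obtain the left-hand side of the first formula, we add a copy $C$ of $C_a$
on a thin torus around~$O'$.

Surgery along $O$ with framing $0$ produces again a solid torus, whose core
is~$O'$. In the complement of $O'$ in this new solid torus, we can push $C$
out to a framed curve $C_b$ near the boundary. Such an isotopy is composed
of isotopies in the complement of $O$ and of slides over~$O$. By
Lemma~\ref{Moves}, the left-hand side is therefore $W_{b,r}(x,\fS y)$.

To determine $b=(l',m')$, note that a slide over $O$ preserves the linking
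number of $C$ and~$O$. This number is $-m$ at the beginning and $l'$ at the
end. A slide also preserves the sum of the winding number of $C$ and its
linking number with~$O'$. This sum is $l$ at the beginning and $m'$ at the
end. Hence $b=(-m,l)=\gs a$.
\end{proof}

\subsection{}\label{Act}
From now on, we treat two cases in parallel.

In the \emph{pivotal case}, we assume that $\cC$ is pivotal and consider the
group~$\Gamma$. To its generators $\gt$ and~$\gr$, we assign the operators
\[
\fT:=\hat\theta\qquad\text{and}\qquad\fR:=(\hat\theta'\,\fS\,\hat\theta)^{-1}
\]
For every pair $a=(l,m)$ of relatively prime integers, we set
$W_a:=W_{a,l-m}$.

In the \emph{general case}, we use no pivotal structure and consider the
group~$\Theta$. To its generators $\gs$ and~$\gt^2$, we assign the operators
$\fS$ and~$\hat\vartheta$. We only admit pairs for which $lm$ is even, a
condition that is preserved by~$\Theta$, and set $W_a:=W_{a,-1}$.

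In both cases, $W_{(0,1)}$ and $W_{(-1,0)}$ are the two pairings that occur
in Lemma~\ref{Pair}.

\begin{cor}
These assignments define a projective representation on~$Z$, of $\Gamma$ in
the pivotal case and of $\Theta$ in the general case. If an operator $A$
represents the group element~$g$, then
\[
A\,W_a(x,y)=W_{ga}(x,Ay)
\]
In the pivotal case, $\fR^{-1}$ is the multiplication
by~$\hat\theta'\Lambda$.
\end{cor}

\begin{proof}
For $\fS$, $\hat\vartheta$, and~$\fT$, the formula is contained in
Theorem~\ref{Equi}. The three factors of $\fR^{-1}$ transform the indices
$(l,m;r)$ successively into
\[
(l+m,m;r+m)\qquad(-m,l+m;r+m)\qquad(l,l+m;r-l)
\]
For $r=l-m$, this proves the formula for~$\fR^{-1}$. It therefore holds for
every word in the generators. If such a word is trivial in the group, the
corresponding operator is a scalar by Lemma~\ref{Pair}. Finally, $\gr$ fixes
$(0,1)$, so $\fR^{-1}$ is the multiplication by
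$\fR^{-1}1=\hat\theta'\fS1=\hat\theta'\Lambda$.
\end{proof}

If $\cC$ is modular, then $\gs=\gt^{-1}\gr^{-1}\gt^{-1}$ is represented
by~$\fS$, so that we recover the usual action of the modular
group.\endnote{\cite{Ly1}; \cite{LMSS2}. Mapping class group actions for
centers of pivotal categories that are not spherical are constructed
in~\cite{MW}. For the role of the theta group in the theory of
super-modular categories, see~\cite{BRWZ}.} The kernel of a projective
representation consists of the elements that act by scalars. For the
space~$Z$, this means that the scalar is the same in all degrees.

\section{The action of the Galois group}\label{SecGal}

\subsection{}\label{Braid}
In this section, we assume that $K=\Fp$. By Lemma~\ref{Twist}, we can fix a
natural number $N$ such that $\vartheta^N=\id$, and such that also
$\theta^N=\id$ in the pivotal case.

An element of the braid group $B_n$, with the standard generators
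$\sigma_1,\dots,\sigma_{n-1}$, defines a natural isomorphism from
$X_1\ot\dots\ot X_n$ to a permuted tensor product. Let $J_n$ be the normal
subgroup of those pure braids that act as the identity for all objects
$X_1,\dots,X_n$, and let $G_n:=B_n/J_n$. Furthermore, we set
\[
y_i:=\sigma_{i-1}\cdots\sigma_1\sigma_1\cdots\sigma_{i-1}
\]
so that $y_1=1$. For $m\ge2$, let $\beta_m\in B_{m+1}$ be the positive braid
that rotates a regular $m$-gon through the angle $2\pi/m$ and keeps its
center fixed.

\begin{lemma}\leavevmode
\begin{enumerate}
\item The group $G_n$ is finite.
\item If $w$ is a word in two letters with
$w(\sigma_1^2,\sigma_2^2)\in J_3$, then $w(y_i,\sigma_i^2)\in J_n$ for all
$n$ and all $i<n$.
\item We have $\sigma_i^{4N}\in J_n$ and $\beta_m^{2Nm}\in J_{m+1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
As the tensor product is exact, the action of a pure braid is determined by
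its action on $P^{\ot n}$, where $P$ is a projective generator. The pure
braid group is finitely generated, and a finitely generated group of
matrices over $\Fp$ is finite. This proves the first assertion.

The braids $y_i$ and $\sigma_i^2$ act in the same way as $\sigma_1^2$ and
$\sigma_2^2$ do for the three objects $X_1\ot\dots\ot X_{i-1}$, $X_i$,
and~$X_{i+1}$. This proves the second assertion.

Finally, the square of the full twist on $n$ strands acts as the product of
the commuting morphisms $\vartheta_{X_1\ot\dots\ot X_n}$ and
$\vartheta_{X_1}^{-1}\ot\dots\ot\vartheta_{X_n}^{-1}$. Since $\sigma_i^2$
and $\beta_m^m$ are full twists on $2$ and on $m+1$ strands, the third
assertion follows.
\end{proof}

\subsection{}\label{Conj}
The monic polynomials of degree $n$ without multiple roots form a variety
over~$\Q$, whose complex points have the fundamental group~$B_n$. The group
$\Gal(\overline\Q/\Q)$ therefore has an outer action on the profinite
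completion~$\widehat B_n$. We need the following description of this action,
which was proposed by Drinfel'd and proved by Y.~Ihara and
M.~Matsumoto.\endnote{\cite{Dr}, \S~4; \cite{IM}.} Let
$\chi:\Gal(\overline\Q/\Q)\to\widehat\Z^\times$ be the cyclotomic character.
There is a continuous map $\gamma\mapsto f_\gamma$ from
$\Gal(\overline\Q/\Q)$ to the free profinite group on two generators, with
$f_1=1$, such that, for every~$n$, the outer action of $\gamma$ on
$\widehat B_n$ is represented by the automorphism
\[
\sigma_i\mapsto
f_\gamma(y_i,\sigma_i^2)^{-1}\,\sigma_i^{\chi(\gamma)}\,
f_\gamma(y_i,\sigma_i^2)
\]
What matters for us is that $f_\gamma$ does not depend on~$n$.

\begin{prop}
There is a multiple $M$ of $4N$ with the following property: If $m\ge2$, and
if $q\equiv1\pmod M$ is prime to~$m$, then $\beta_m^q$ and $\beta_m$ are
conjugate in~$G_{m+1}$.
\end{prop}

\begin{proof}
(1) Consider those $\gamma$ for which $\chi(\gamma)\equiv1\pmod{4N}$ and for
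which $f_\gamma(\sigma_1^2,\sigma_2^2)$ has trivial image in the finite
group~$G_3$. They form an open neighborhood of the unit element, which
contains an open subgroup~$U$. Since $\chi$ is surjective, $\chi(U)$ is open
in~$\widehat\Z^\times$. It therefore contains all units that are congruent
to~$1$ modulo a suitable multiple $M$ of~$4N$.

\step2 Let $\gamma\in U$, and let $n$ be arbitrary. By the second part of
Lemma~\ref{Braid} and by continuity, $f_\gamma(y_i,\sigma_i^2)$ has trivial
image in~$G_n$. By the third part, $\sigma_i^{\chi(\gamma)}$ and $\sigma_i$
have the same image. Hence $\gamma(b)$ and $b$ have the same image in~$G_n$
for every $b\in\widehat B_n$.

\step3 The assignment $t\mapsto X^{m+1}-tX$ is a morphism, defined
over~$\Q$, from the multiplicative group to our variety of polynomials of
degree $m+1$. When $t$ runs around the unit circle, the roots describe the
braid~$\beta_m$. The Galois group acts on the geometric fundamental group
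$\widehat\Z$ of the multiplicative group through~$\chi$, and outer actions
are functorial. Therefore, $\gamma(\beta_m)$ is conjugate to
$\beta_m^{\chi(\gamma)}$ in~$\widehat B_{m+1}$.

\step4 As $q$ is prime to~$Mm$, we can choose $\gamma\in U$ with
$\chi(\gamma)\equiv q\pmod{Mm}$. In $G_{m+1}$, we then have
$\gamma(\beta_m)=\beta_m$ by the second step and
$\beta_m^{\chi(\gamma)}=\beta_m^q$ by Lemma~\ref{Braid}. The assertion now
follows from the third step.
\end{proof}

\subsection{}\label{Orbit}
With this number~$M$, we obtain the following orbit theorem, in both cases
of Paragraph~\ref{Act}. The two invariance properties on which its proof
rests are those that Sommerh\"auser and Zhu isolated for their
indicators.\endnote{\cite{SZ}, Par.~1.3 and~8.4.}

\begin{thm}
If $(l,m)\equiv(0,1)\pmod{2M}$, then $W_{(l,m)}=W_{(0,1)}$.
\end{thm}

\begin{proof}
(1) We write $a\approx b$ if $W_a=W_b$. By Corollary~\ref{Act}, this
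equivalence relation is invariant under~$\Theta$. Since $\gt^M$ and its
conjugate $\gr^M$ are represented by the identity, we have
\[
(l,m)\approx(l+Mm,m)\qquad\text{and}\qquad(l,m)\approx(l,m+Ml)
\]

\step2 We claim that $(l,m)\approx(ql,m)$ if $m\ge2$ and if
$q\equiv1\pmod M$ is prime to~$m$. The closure of $\beta_m^l$ consists of
the core and the curve $C_{(l,m)}$, the latter with framing $l(m-1)$ and
rotation number~$-m$. The link that defines $W_{(l,m)}$ arises from it by
adding curls to this curve, outside of the braid. For $W_{(ql,m)}$, we need
the braid $\beta_m^{ql}$, the same curls, and further curls that represent
$\theta^{(q-1)l}$ in the pivotal case and $\vartheta^{(q-1)l/2}$ in the
general case. These further curls act as the identity and can be omitted.

By Proposition~\ref{Conj}, there is a braid $b$ such that
$\beta_m^{ql}\equiv b\beta_m^lb^{-1}$ modulo~$J_{m+1}$. If we place the
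bands outside of the braid, the morphism $F$ of Paragraph~\ref{Inv} depends
on the braid only through the natural isomorphism that it defines. We can
therefore replace $\beta_m^{ql}$ by $b\beta_m^lb^{-1}$. The closure of this
braid is isotopic to the closure of~$\beta_m^l$, with the same framings and
rotation numbers. The isotopy respects the colors, because the two
components have the distinct winding numbers $1$ and~$m$. The claim now
follows from Proposition~\ref{Inv}.

\step3 Now suppose that $(l,m)\equiv(0,1)\pmod{2M}$. If $l=0$, then $m=1$.
Otherwise, we can assume by the first step that $m\ge2$. Both $l$ and $M$
are prime to~$m$, so that there is an integer~$q$, necessarily prime to~$m$,
with
\[
q\equiv1\pmod M\qquad\text{and}\qquad ql\equiv M\pmod m
\]
As $M$ divides~$l$, we even have $ql\equiv M\pmod{Mm}$. The first two steps
give $(l,m)\approx(ql,m)\approx(M,m)$. If we write $m=1+2jM$ and use that
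$\gr^2\in\Theta$, we get
\[
(M,m)=\gr^{-2j}(M,1)\approx\gr^{-2j}(0,1)=(0,1)
\]
as asserted.
\end{proof}

\section{The congruence subgroup theorem}\label{SecCong}

\subsection{}\label{Spec}
We now return to an arbitrary algebraically closed field~$K$. To apply the
results of Section~\ref{SecGal}, we specialize the category.

\begin{lemma}
For every $n\ge0$, there are a finitely generated subring $R\subset K$ and a
basis of $Z^0\oplus\dots\oplus Z^n$ with the following properties:
\begin{enumerate}
\item The matrices of the operators assigned to the generators in
Paragraph~\ref{Act} are invertible over~$R$.
\item Under every ring homomorphism $R\to\Fp$, they become the matrices of
the corresponding operators for a factorizable category over~$\Fp$, which is
pivotal in the pivotal case.
\item A relation $\theta^N=\id$ or $\vartheta^N=\id$ that holds in $\cC$
also holds in this category.
\end{enumerate}
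\end{lemma}

\begin{proof}
Write $\cC$ as the category of finite-dimensional modules over a
finite-dimensional algebra~$A$. The tensor product, being exact, has the
form $B\ot_{A\ot_KA}(X\ot_KY)$ for a bimodule $B$ that is projective over
$A\ot_KA$. The associativity and unit constraints, the braiding, and the
twist are then bimodule isomorphisms, and their axioms are finitely many
identities. To these data, we add a dual object $P^*$ of the regular module
$P:=A$, together with $\ev_P$ and~$\coev_P$.

All of this is defined over some finitely generated ring~$R$, with modules
that are free over~$R$ and with $B$ still projective. Every specialization
is then a finite braided category with an exact tensor product, in which the
projective generator has a dual. It is rigid, because the cokernel of a
morphism between objects with duals has the kernel of the transpose as its
dual.

The coend is the cokernel of the morphism from $\End(P)\ot_K(P^*\ot P)$ to
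$P^*\ot P$ that expresses dinaturality. Its structure morphisms, the
pairing~$\omega$, and the operators $\hat\vartheta$, $\hat\theta$,
and~$\hat\theta'$ are determined by their defining equations for $X=Y=P$.
Their formation therefore commutes with specialization, and the third
assertion holds.

We enlarge $R$ so that the integral, a copairing inverse to~$\omega$, and
the first $n+2$ terms of a free resolution of $\one$ are defined over~$R$.
By generic freeness, we can invert one further element so that the kernels,
images, and cokernels of the finitely many maps involved become free. Then
the specializations still satisfy $\End(\one)=\Fp$ and $\Lambda\neq0$, the
resolution remains exact, and $Z^0,\dots,Z^n$ are computed by base change.
Finally, we invert the determinants of our matrices.
\end{proof}

\subsection{}\label{Main}
We can now prove the main result.

\begin{thm}
Let $\cC$ be a factorizable finite tensor category over an algebraically
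closed field of arbitrary characteristic.
\begin{enumerate}
\item If $\cC$ is pivotal and its twist $\theta$ has finite order~$N$, then
the kernel of the projective representation of $\Gamma$ on
$Z=\Ext^*_\cC(\one,L)$ is a congruence subgroup of level~$N$.
\item If the double twist $\vartheta$ has finite order~$N$, then the kernel
of the projective representation of $\Theta$ on $Z$ is a congruence subgroup
of level $2N$ or~$4N$.
\end{enumerate}
The same statements hold for the center $Z^0$ in place of~$Z$. The
finiteness assumptions are necessary, and they are always satisfied in
positive characteristic.
\end{thm}

\begin{proof}
(1) Suppose first that $K=\Fp$, and choose $M$ as in
Proposition~\ref{Conj}. For $g\in\Gamma(2M)$, we have
$W_{g(0,1)}=W_{(0,1)}$ by Theorem~\ref{Orbit}. If we use this for
$\gs^{-1}g\gs$ and apply~$\gs$, we also get $W_{g(-1,0)}=W_{(-1,0)}$. By
Corollary~\ref{Act} and Lemma~\ref{Pair}, $g$ acts on $Z$ by a scalar. The
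kernel is therefore a congruence subgroup.

In the first case, it is normal in $\Gamma$ and contains~$\gt^N$, so that it
contains $\Gamma(N)$ by Lemma~\ref{Level}. In the second case, it is normal
in $\Theta$ and contains~$\gt^{2N}$, so that it contains $\Gamma(4N)$ by the
same lemma with $k=2$. Note that the number $M$ has disappeared from these
conclusions, and that they only require $\theta^N=\id$ or
$\vartheta^N=\id$, respectively.

\step2 Now let $K$ be arbitrary, and let $g$ be an element of $\Gamma(N)$
or $\Gamma(4N)$, respectively. Write $g$ as a word in the generators, fix
$n\ge0$, and choose $R$ as in Lemma~\ref{Spec}. By the first step, the
matrix of this word on $Z^0\oplus\dots\oplus Z^n$ becomes scalar under every
homomorphism $R\to\Fp$, for every prime~$p$. In a finitely generated
integral domain, the maximal ideals have finite residue fields and
intersection zero. The matrix is therefore itself scalar. As $n$ was
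arbitrary, $g$ lies in the kernel.

\step3 Suppose that $\Gamma(N')$ is contained in the kernel for~$Z^0$. In
the first case, $\hat\theta^{N'}\Lambda$ is then a multiple of~$\Lambda$. By
Paragraph~\ref{Coend}, $\theta^{N'}$ is a scalar, and evaluation on $\one$
shows that this scalar is~$1$. Hence $N$ divides~$N'$. In the second case,
$N'$ is even because $\gt^{N'}\in\Theta$, and the same argument gives
$\vartheta^{N'/2}=\id$, so that $2N$ divides~$N'$. This proves the
assertions about the level, for $Z^0$ as well as for~$Z$, and it shows that
the finiteness assumptions are necessary. In positive characteristic, they
hold by Lemma~\ref{Twist}.
\end{proof}

By combining the theorem with Lemma~\ref{Lift}, we see that the congruence
theorem of Dong, Lin, and Ng extends as well:

\begin{cor}
In the situation of the first part of the theorem, let $\rho$ be a linear
lift of the projective representation of $\Gamma$ on $Z$ or on~$Z^0$. Then
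the kernel of $\rho$ is a congruence subgroup. Its level $n$ is the order of
$\rho(\gt)$ and satisfies $N\mid n\mid12N$.
\end{cor}

\section{The case of the Drinfel'd double}\label{SecDouble}

\subsection{}\label{Hopf}
Let $H$ be a finite-dimensional Hopf algebra, and let
$D=H^{*\mathrm{cop}}\ot H$ be its Drinfel'd double, with Drinfel'd
element~$u$. The order of $u$ is the exponent of~$H$. The category of
finite-dimensional $D$-modules is factorizable. Its coend is $D^*$ with the
coadjoint action, $\Lambda$ is a right integral $\rho_D\in D^*$, and
$\vartheta$ is the action of $(uS_D(u))^{-1}$. In positive characteristic,
the second part of Theorem~\ref{Main} therefore applies to the Hochschild
cohomology of $D$ for every~$H$, and the first part applies whenever $S^2$
is the conjugation by a grouplike element.

Suppose now that $S^2=\id$. Then $u$ is central, and for the pivotal
structure inherited from vector spaces, $\theta$ and $\theta'$ are the
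actions of $u^{-1}$ and~$S_D(u^{-1})$. The space $Z^0$ is the commutative
algebra of symmetric linear forms on $D$ under convolution, with
unit~$\eps_D$. It contains the evaluation form $e(\varphi\ot h):=\varphi(h)$,
which is invariant under the antipode and has the inverse
$e^{-1}(\varphi\ot h)=\varphi(S(h))$. We use the known
formulas\endnote{\cite{SZ}, Par.~2.2 and~2.3. They are proved there for
arbitrary finite-dimensional Hopf algebras.}
\[
\rho_D(ux)=\rho_D(u)\,e(x)\qquad
\rho_D(S_D(u^{-1})x)=\rho_D(S_D(u^{-1}))\,e^{-1}(x)
\]
as well as
\[
\rho_D(u)=\rho_H(S^{-1}\Lambda_H)\qquad
\rho_D(u^{-1})=\rho_H(S^2\Lambda_H)\qquad
\rho_D(S_D(u^{-1}))=\rho_H(\Lambda_H)
\]
where $\Lambda_H\in H$ is a left integral and $\rho_H\in H^*$ is a right
integral. Since
$\rho_H(S\Lambda_H)=\rho_H(\Lambda_H)\neq0$,\endnote{\cite{Ra}, Prop.~1.}
we can normalize $\rho_D$ so that all three numbers are equal to~$1$.

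By Corollary~\ref{Act}, our operators are then given on $Z^0$ by
\[
(\fT\psi)(x)=\psi(u^{-1}x)\qquad\qquad\fR\psi=\psi e
\]
We identify a central element $z\in D$ with the form $x\mapsto\rho_D(zx)$.
Because $\rho_D(zx_{(1)})x_{(2)}=\rho_D(z_{(1)}x)S_D(z_{(2)})$, these
operators become
\[
\fT(z)=u^{-1}z\qquad\qquad\fR(z)=z_{(1)}\,e(z_{(2)})
\]
For a semisimple Hopf algebra in characteristic zero, this is the action
considered by Sommerh\"auser and Zhu.\endnote{\cite{SZ}, Par.~6.2--6.5.}

\subsection{}\label{Double}
Their theorem now holds without change for all involutory Hopf algebras:

\begin{thm}
Let $H$ be a finite-dimensional Hopf algebra with $S^2=\id$ over an
arbitrary field, and let $N$ be its exponent. Then $\gt\mapsto\fT$ and
$\gr\mapsto\fR$ define a linear representation of the modular group on the
center of $D(H)$, and also on the Hochschild cohomology of~$D(H)$. In both
cases, the kernel is a congruence subgroup of level~$N$.
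\end{thm}

\begin{proof}
(1) We can assume that the field is algebraically closed. The exponent is
finite: In positive characteristic, this is Lemma~\ref{Twist}, and in
characteristic zero, $H$ is semisimple.\endnote{\cite{LR}; \cite{EG},
Thm.~4.3.} By Corollary~\ref{Main}, it only remains to show that the
representation is linear. By Corollary~\ref{Act}, the two defining relations
hold on all of $Z$ up to scalars, so that it suffices to test them on the
element $\eps_D\in Z^0$. We set $V:=\fT\fR\fT$.

\step2 We have $\fT\eps_D=\eps_D$, $\fR\eps_D=e$, $\fT e=\rho_D$, and
$\fR\rho_D=\rho_D$. Both $V$ and $\fR\fT\fR$ therefore map $\eps_D$
to~$\rho_D$, which shows that $V=\fR\fT\fR$.

\step3 The element $g:=uS_D(u^{-1})$ is central and grouplike. It has the
form $g=\alpha\ot a$ for grouplike elements $\alpha\in H^*$ and $a\in H$,
and $g^{-1}=\alpha^{-1}\ot a^{-1}$. The formula $(G\psi)(x):=\psi(gx)$
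defines an algebra automorphism $G$ of $Z^0$ that commutes with~$\fT$. From
Paragraph~\ref{Hopf}, we get
\[
\fT\rho_D=G^{-1}(e^{-1})
\]
Evaluating this on the unit element gives $1=e^{-1}(g^{-1})=\alpha(a)^{-1}$.

Now define $\kappa\in D^*$ by $\kappa(\varphi\ot h):=\varphi(a)\alpha(h)$.
As $g$ is central, we have $g(\varphi\ot h)=\varphi\alpha\ot ah$, and
therefore
\[
(Ge)(\varphi\ot h)=\varphi(ah_{(1)})\,\alpha(h_{(2)})
=(e\kappa)(\varphi\ot h)
\]
In the same way, we get $G^{-1}e=e\kappa^{-1}$. Furthermore, for dual bases
$b_i$ and~$b_i^*$, we have
$u^{-1}(\varphi\ot h)=\sum_i\varphi b_i^*\ot b_ih$, which yields
$\fT\kappa=\alpha(a)\kappa=\kappa$.

\step4 We now find on the one hand that
\[
V^2\eps_D=\fR\fT\fR\rho_D=e\,G^{-1}(e^{-1})=\kappa
\]
On the other hand, we have $V^{-1}\eps_D=\fT^{-1}(e^{-1})=G\rho_D$, and
therefore
\[
V^{-2}\eps_D=\fT^{-1}\fR^{-1}(Ge)=\fT^{-1}\kappa=\kappa
\]
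Hence $V^4\eps_D=\eps_D$, which proves the second relation.
\end{proof}

\addcontentsline{toc}{section}{Notes}
\theendnotes

\addcontentsline{toc}{section}{Bibliography}
\renewcommand{\refname}{Bibliography}
\begin{thebibliography}{99}

\bibitem{Ban} P.~Bantay, The kernel of the modular representation and the
Galois action in RCFT, Commun.\ Math.\ Phys.\ 233 (2003), 423--438.

\bibitem{Be} F.~R.~Beyl, The Schur multiplicator of $\SL(2,\Z/m\Z)$ and the
congruence subgroup property, Math.\ Z.\ 191 (1986), 23--42.

\bibitem{BRWZ} P.~Bonderson, E.~C.~Rowell, Z.~Wang, Q.~Zhang, Congruence
subgroups and super-modular categories, Pacific J.\ Math.\ 296 (2018),
257--270.

\bibitem{CKWZ} L.~Chang, Q.~T.~Kolt, Z.~Wang, Q.~Zhang, Modular data of
non-semisimple modular categories, arXiv:2404.09314.

\bibitem{CG} A.~Coste, T.~Gannon, Congruence subgroups and rational
conformal field theory, arXiv:math/9909080.

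\bibitem{DLN} C.~Dong, X.~Lin, S.-H.~Ng, Congruence property in conformal
field theory, Algebra Number Theory 9 (2015), 2121--2166; arXiv:1201.6644.

\bibitem{Dr} V.~G.~Drinfel'd, On quasitriangular quasi-Hopf algebras and a
group closely connected with $\Gal(\overline\Q/\Q)$, Leningrad Math.\ J.\ 2
(1991), 829--860.

\bibitem{Et} P.~Etingof, On Vafa's theorem for tensor categories, Math.\
Res.\ Lett.\ 9 (2002), 651--657.

\bibitem{EG} P.~Etingof, S.~Gelaki, On the exponent of finite-dimensional
Hopf algebras, Math.\ Res.\ Lett.\ 6 (1999), 131--140.

\bibitem{EGNO} P.~Etingof, S.~Gelaki, D.~Nikshych, V.~Ostrik, Tensor
categories, Math.\ Surveys Monogr.\ 205, Amer.\ Math.\ Soc., 2015.

\bibitem{ENO} P.~Etingof, D.~Nikshych, V.~Ostrik, On fusion categories,
Ann.\ of Math.\ 162 (2005), 581--642.

\bibitem{FS} J.~Farnsteiner, C.~Schweigert, Frobenius-Schur indicators and
the mapping class group of the torus, Lett.\ Math.\ Phys.\ 112 (2022).

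\bibitem{FY} P.~Freyd, D.~N.~Yetter, Coherence theorems via knot theory,
J.~Pure Appl.\ Algebra 78 (1992), 49--76.

\bibitem{Fr} M.~Fried, Fields of definition of function fields and Hurwitz
families -- groups as Galois groups, Comm.\ Algebra 5 (1977), 17--82.

\bibitem{Fu} H.~Furusho, Galois action on knots I: Action of the absolute
Galois group, Quantum Topol.\ 8 (2017), 295--360.

\bibitem{IM} Y.~Ihara, M.~Matsumoto, On Galois actions on profinite
completions of braid groups, in: Recent developments in the inverse Galois
problem, Contemp.\ Math.\ 186, Amer.\ Math.\ Soc., 1995, 173--200.

\bibitem{KL} T.~Kerler, V.~Lyubashenko, Non-semisimple topological quantum
field theories for 3-manifolds with corners, Lecture Notes in Math.\ 1765,
Springer, 2001.

\bibitem{LR} R.~G.~Larson, D.~E.~Radford, Finite dimensional cosemisimple
Hopf algebras in characteristic 0 are semisimple, J.~Algebra 117 (1988),
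267--289.

\bibitem{LMSS1} S.~Lentner, S.~N.~Mierach, C.~Schweigert,
Y.~Sommerh\"auser, Hochschild cohomology and the modular group, J.~Algebra
507 (2018), 400--420.

\bibitem{LMSS2} S.~Lentner, S.~N.~Mierach, C.~Schweigert,
Y.~Sommerh\"auser, Hochschild cohomology, modular tensor categories, and
mapping class groups, arXiv:2003.06527.

\bibitem{LMSS3} S.~Lentner, S.~N.~Mierach, C.~Schweigert,
Y.~Sommerh\"auser, Hochschild cohomology, modular tensor categories, and
mapping class groups II, arXiv:2608.11193.

\bibitem{Ly1} V.~Lyubashenko, Modular transformations for tensor
categories, J.~Pure Appl.\ Algebra 98 (1995), 279--327.

\bibitem{Ly2} V.~Lyubashenko, Invariants of 3-manifolds and projective
representations of mapping class groups via quantum groups at roots of
unity, Commun.\ Math.\ Phys.\ 172 (1995), 467--516.

\bibitem{LM} V.~Lyubashenko, S.~Majid, Braided groups and quantum Fourier
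transform, J.~Algebra 166 (1994), 506--528.

\bibitem{MW} L.~M\"uller, L.~Woike, The distinguished invertible object as
ribbon dualizing object in the Drinfeld center, Selecta Math.\ 30 (2024).

\bibitem{NS} S.-H.~Ng, P.~Schauenburg, Congruence subgroups and generalized
Frobenius-Schur indicators, Commun.\ Math.\ Phys.\ 300 (2010), 1--46.

\bibitem{Ra} D.~E.~Radford, The trace function and Hopf algebras,
J.~Algebra 163 (1994), 583--622.

\bibitem{Se} P.~Selinger, A survey of graphical languages for monoidal
categories, in: New structures for physics, Lecture Notes in Phys.\ 813,
Springer, 2011, 289--355.

\bibitem{Sh1} K.~Shimizu, On unimodular finite tensor categories, Int.\
Math.\ Res.\ Not.\ 2017, 277--322.

\bibitem{Sh2} K.~Shimizu, Non-degeneracy conditions for braided finite
tensor categories, Adv.\ Math.\ 355 (2019), 106778.

\bibitem{SZ} Y.~Sommerh\"auser, Y.~Zhu, Hopf algebras and congruence
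subgroups, Mem.\ Amer.\ Math.\ Soc.\ 219 (2012), no.~1028; arXiv:0710.0705.

\bibitem{Tr} B.~Trace, On the Reidemeister moves of a classical knot, Proc.\
Amer.\ Math.\ Soc.\ 89 (1983), 722--724.

\bibitem{Vi} A.~Virelizier, Kirby elements and quantum invariants, Proc.\
London Math.\ Soc.\ 93 (2006), 474--514.

\bibitem{Wo} K.~Wohlfahrt, An extension of F.~Klein's level concept,
Illinois J.\ Math.\ 8 (1964), 529--535.

\end{thebibliography}
\end{document}
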